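\documentclass[11pt]{amsart}
\usepackage[totalwidth=440pt, totalheight=640pt]{geometry}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\td}{\operatorname{tr.deg}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pa}{\partial}

\begin{document}

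\title[Differential order of iterates]
{Differential order of iterates and hypertranscendence of fractional iterates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the algebraic differential equations satisfied by the integral and fractional iterates of a function. Our main result is that, for any differentially algebraic function $f$, the least order of an equation satisfied by the $n$-th iterate of $f$ is $n\tau(f)+O(1)$, where $\tau(f)$ is an integer.

Answering a question of L.~Rubel, W.~Bergweiler proved that the iterates of a transcendental entire function $g$ satisfy no common algebraic differential equation. We show that the $n$-th iterate satisfies no equation of order less than $n$, and that $g$ has a differentially algebraic $k$-th iterative root only if $k$ divides $\tau(g)$. In particular no analytic iterative root of $e^z$, $e^z-1$, $ze^z$ or $\sin z$ is differentially algebraic, and Kneser's half-exponential function is hypertranscendental. We also treat irrational iterates at a fixed point, and we show that a differentially algebraic local conjugacy between rational functions of exponentials is affine up to iterates.
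\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In \cite{Har} G.~H.~Hardy showed that no function built from exponentials, logarithms and algebraic operations grows like a solution of
\begin{equation}\label{eq:half}
f(f(x))=e^x ,
\end{equation}
and in \cite{Kn} H.~Kneser constructed a real analytic solution of this equation. It follows from the work of M.~Rosenlicht \cite{Ro} that a solution of \eqref{eq:half} \emph{which lies in a Hardy field} satisfies no algebraic differential equation. On the complex side, J.~F.~Ritt \cite{Ri}, and later P.-G.~Becker and W.~Bergweiler \cite{BB}, found all the differentially algebraic solutions of the equations of Schr\"oder, B\"ottcher and Abel for rational maps. M.~Boshernitzan and L.~Rubel \cite{BR} related this question to the existence of one equation satisfied by all the iterates. Bergweiler \cite{Be} proved that no such equation exists for a transcendental entire function, and that its Poincar\'e functions are hypertranscendental. M.~Aschenbrenner and Bergweiler \cite{AB} obtained stronger statements for iterative logarithms.

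These theorems of complex dynamics concern the whole family of iterates, and they do not decide whether one given fractional iterate is differentially algebraic. For example, the Poincar\'e functions of $\exp\circ\exp$ are hypertranscendental, although this map has an elementary square root. As far as we know the question has remained open even for Kneser's function. The purpose of this paper is to answer it, by attaching an integer to every differentially algebraic map.

\begin{definition}
The \emph{differential order} $\ord f$ of an analytic function or a formal power series $f$ is the least $r$ such that $P(z,f,f',\dots,f^{(r)})=0$ for some non-zero polynomial $P$ with complex coefficients. If there is no such $r$, we put $\ord f=\infty$ and call $f$ \emph{hypertranscendental}. Otherwise $f$ is \emph{differentially algebraic}.
\end{definition}

\noindent Equivalently, $\ord f$ is the transcendence degree of $\CC(z,f,f',\dots)$ over $\CC(z)$.

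\begin{notation}
A \emph{self-map} is one of the following: a non-constant holomorphic map of a domain of $\CC$ into itself, a non-constant real analytic map of an open interval into itself, or a non-constant formal power series $f\in\CC[[z-\xi]]$ with $f(\xi)=\xi$. We write $f^n$ for the $n$-th iterate of $f$.
\end{notation}

The order of a composite is at most the sum of the orders (\emph{see} for example \cite{AST}), so $\ord f^n$ grows at most linearly. Our main Theorem determines this growth.

\begin{theorem}\label{MainThm}
Let $f$ be a differentially algebraic self-map. There are an integer $\tau(f)\ge 0$ and a constant $c$ such that
\[
n\,\tau(f)\ \le\ \ord f^n\ \le\ n\,\tau(f)+c\qquad\text{for all } n\ge 1 .
\]
\end{theorem}

It follows that $\tau(f)\le\ord f$ and $\tau(f^k)=k\,\tau(f)$. Since $\tau$ takes integer values, it is an obstruction to extracting iterative roots whenever it is non-zero. This is always so for transcendental entire functions.

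\begin{theorem}\label{thm:entire}
Let $g$ be a transcendental entire function.
\begin{enumerate}[\rm(1)]
\item For every $n\ge1$ we have $\ord g^n\ge n$.
\item If a differentially algebraic self-map $f$ satisfies $f^k=g$, then $g$ is differentially algebraic, $1\le\tau(g)\le \ord g$, and $k$ divides $\tau(g)$.
\end{enumerate}
\end{theorem}

The inequality (1) is a quantitative form of Bergweiler's theorem. For $g=\exp$ it is an equality, and that case is classical \cite{Ba}. The bound $k\le\ord g$ given by (2) is attained by $g=\exp^k$. If $g$ satisfies an equation of the first order, as $e^z$, $e^z-1$, $ze^z$, $\sin z$ and $z+\sin z$ do, then \emph{every} self-map $f$ with $f^k=g$ and $k\ge2$ is hypertranscendental. This applies to all real analytic solutions of \eqref{eq:half}.

At a fixed point we can also exclude irrational iterates. If $g\in z\CC[[z]]$ has a multiplier $\lambda=g'(0)\neq0$ which is not a root of unity, there is a formal coordinate $\zeta$ in which $g$ reads $\zeta\mapsto\lambda\zeta$. Once $\log\lambda$ is chosen, the \emph{regular iterate} $g^t$ is the series which reads $\zeta\mapsto e^{t\log\lambda}\zeta$.

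\begin{theorem}\label{thm:fixed}
Let $g$ be such a series, and assume that it is differentially algebraic with $\tau(g)>0$. If a non-zero differentially algebraic series $f\in z\CC[[z]]$ commutes with $g$, then $f^k=g^m$ for some integers $k\ge1$ and $m$ such that $k$ divides $m\,\tau(g)$. In particular, if $|\lambda|\ne1$ and $t$ is real, then $g^t$ is hypertranscendental unless $t\,\tau(g)\in\ZZ$.
\end{theorem}

For maps of exponential type we describe the differentially algebraic local conjugacies. This is an analogue, for transcendental maps, of the theorem of Becker and Bergweiler.

\begin{theorem}\label{thm:conj}
Let $g(z)=R(e^{az})$ and $h(z)=S(e^{bz})$, where $R,S$ are non-constant rational functions and $ab\ne0$. Let $p,q\ge1$, let $z_0$ be a fixed point of $g^p$, and let $f\in\CC[[z-z_0]]$ be a non-constant series such that $f(z_0)$ is a fixed point of $h^q$ and $f\circ g^p=h^q\circ f$. If $f$ is differentially algebraic, then $p=q$ and
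\[
h^j\circ f=A\circ g^i
\]
for some $i,j\ge0$ and some affine map $A$. If $g=\lambda e^z$ and $h=\mu e^z$, then $\lambda=\mu$ and we may take for $A$ the identity.
\end{theorem}

The proof of Theorem \ref{thm:conj} lets us drop the analyticity assumption in \eqref{eq:half}.

\begin{corollary}\label{cor:smooth}
Let $r\ge1$ and let $f:\RR\to\RR$ be a function of class $C^r$ which commutes with $\exp$ and satisfies $x<f(x)<e^x$ for all $x$. Then $f$ satisfies no algebraic differential equation of order at most $r$. This holds in particular for every $C^r$ solution of $f^k=\exp$ with $k\geq 2$.
\end{corollary}

We do not treat irrational iterates at a parabolic fixed point, nor the positivity of $\tau$ for arbitrary meromorphic functions with poles.

\medskip

In Section \ref{forms} we express differential orders by means of K\"ahler differentials, a device which goes back to J.~Johnson \cite{J} and J.~Ax \cite{Ax}. In Section \ref{variations} we convert them into dimensions of complex vector spaces. Theorem \ref{MainThm} is proved in Section \ref{proofMainThm}. It rests on a lemma of linear algebra which is a form of J.~C.~Willems' separation of a linear system into a controllable and an autonomous part \cite{W}. Section \ref{applications} contains the proofs of the other statements. There we compare two exponential towers by playing a Schanuel inequality against an upper bound for the transcendence degree. This method is used for towers of numbers in \cite{C} and \cite{BPSS}, under transcendence conjectures. For functions the inequality is a theorem of Ax, and our results are unconditional.

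\section{Differential order and differential forms}\label{forms}

Throughout, $K$ is a field with a derivation $\pa$ whose field of constants is $\CC$. Transcendence degrees are taken over $\CC$ unless another base is indicated.

\subsection{Substitutions}

\begin{definition}
A \emph{substitution} of $K$ is a $\CC$-endomorphism $\sigma$ of the field $K$ such that
\begin{equation}\label{eq:chain}
\pa(\sigma a)=\kappa\,\sigma(\pa a)\qquad (a\in K)
\end{equation}
for some $\kappa\in K^\times$.
\end{definition}

A self-map $f$ defines a substitution $\sigma a=a\circ f$, with $\pa=d/dz$ and $\kappa=f'$. According to the type of $f$, the field $K$ is the field of meromorphic functions on the domain, the field of fractions of the ring of complex valued analytic functions on the interval, or $\CC((z-\xi))$.

For non-constant $u,v\in K$ we put $\pa_u=(\pa u)^{-1}\pa$ and
\[
F(u,v)=\CC(u,v,\pa_uv,\pa_u^2v,\dots),\qquad \ord(u,v)=\td F(u,v)-1 .
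\]
The field $F(u,v)$ is stable under $\pa_u$ and $\pa_v$, so it is symmetric in $u$ and $v$. It does not change if $\pa$ is multiplied by an element of $K^\times$. By \eqref{eq:chain} we have $\sigma\pa_u=\pa_{\sigma u}\sigma$, whence $\ord(\sigma u,\sigma v)=\ord(u,v)$. For a self-map $f$ we have $\ord f^n=\ord(z,\sigma^nz)$.

\subsection{The form attached to a pair}

Let $\Omega=\Omega_{K/\CC}$ be the $K$-vector space of K\"ahler differentials. As the characteristic is zero, for every intermediate field $\CC\subset F\subset K$ the map $K\otimes_F\Omega_{F/\CC}\to\Omega$ is injective, and its image $K\,dF$ has dimension $\td F$. We use the Lie derivative $\nabla:\Omega\to\Omega$ and the contraction $\iota:\Omega\to K$, given by
\[
\nabla(a\,db)=\pa a\,db+a\,d(\pa b),\qquad \iota(a\,db)=a\,\pa b .
\]
The ring $D=K[\pa]$ of linear differential operators acts on $\Omega$ through $\nabla$. Since $\iota\nabla=\pa\iota$, the space $\Omega^0=\ker\iota$ is a $D$-submodule.

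\begin{definition}
For non-constant $u,v\in K$ we set
\[
\omega(u,v)=\frac{dv}{\pa v}-\frac{du}{\pa u}\ \in\Omega^0 .
\]
\end{definition}

\noindent These forms are additive:
\begin{equation}\label{eq:cocycle}
\omega(u,w)=\omega(u,v)+\omega(v,w).
\end{equation}

\begin{lemma}\label{lem:dim}
We have $K\,dF(u,v)=K\,du\oplus D\omega(u,v)$. In particular $\ord(u,v)=\dim_KD\omega(u,v)$, and
\begin{equation}\label{eq:triangle}
\ord(u,w)\le\ord(u,v)+\ord(v,w).
\end{equation}
\end{lemma}

\begin{proof}
Put $v_k=\pa_u^kv$ and $\theta_k=dv_k-v_{k+1}\,du$. Then $\theta_0=\pa v\cdot\omega(u,v)$. From $\pa v_k=v_{k+1}\pa u$ we get
\[
\nabla\theta_k=d(v_{k+1}\pa u)-v_{k+2}\,\pa u\,du-v_{k+1}\,d(\pa u)=\pa u\cdot\theta_{k+1}.
\]
So $D\omega(u,v)$ is the span of the $\theta_k$. Together with $du$ these forms span $K\,dF(u,v)$, and the sum is direct because $\iota(du)\neq0$. The inequality \eqref{eq:triangle} now follows from \eqref{eq:cocycle}.
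\end{proof}

A substitution $\sigma$ acts on $\Omega$ by $\sigma(a\,db)=\sigma a\,d(\sigma b)$. Using \eqref{eq:chain} we find
\[
\iota(\sigma\omega)=\kappa\,\sigma(\iota\omega),\qquad
\sigma(\nabla\omega)=\kappa^{-1}\nabla(\sigma\omega)+\iota(\sigma\omega)\,d(\kappa^{-1}).
\]
Hence $\sigma$ preserves $\Omega^0$, and
\begin{equation}\label{eq:sigmaforms}
\nabla(\sigma\omega)=\kappa\,\sigma(\nabla\omega)\quad(\omega\in\Omega^0),\qquad
\kappa^{-1}\sigma\,\omega(u,v)=\omega(\sigma u,\sigma v).
\end{equation}

\section{Spaces of variations}\label{variations}

Fix a substitution $\sigma$ of $K$.

\begin{definition}
A \emph{solution field} is a differential field extension $\cU$ of $K$ with field of constants $\CC$, in which every linear differential system over $K$ has a fundamental matrix, together with an extension of $\sigma$ to $\cU$ which satisfies \eqref{eq:chain}.
\end{definition}

Solution fields exist. Take for $\cU$ the compositum of the Picard--Vessiot extensions of all linear systems over $K$ \cite[Chapters 1 and 10]{PS}. By \eqref{eq:chain}, $\sigma$ is an embedding of differential fields $(K,\pa)\to(\cU,\kappa^{-1}\pa)$. The target has no new constants, and the transform of any linear system over $K$ has a fundamental matrix in it. By the uniqueness of Picard--Vessiot extensions and Zorn's lemma, this embedding extends to $\cU$.

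We fix a solution field $\cU$, and we write
\[
T=\kappa^{-1}\sigma ,
\]
both on $\Omega^0$ and on $\cU$. On $\cU$ this is an injective $\CC$-linear map. For a $D$-module $N$ of finite dimension over $K$ we put $\Sol(N)=\Hom_D(N,\cU)$.

\begin{lemma}\label{lem:sol}
Let $\omega_1,\dots,\omega_k\in\Omega^0$, assume that $N=\sum D\omega_i$ has finite dimension, and put $N^\sigma=\sum D\,T\omega_i$.
\begin{enumerate}[\rm(1)]
\item We have $\dim_\CC\Sol(N)=\dim_KN$. For every $D$-submodule $N'$ of $N$ the restriction $\Sol(N)\to\Sol(N')$ is surjective.
\item There is a $\CC$-linear bijection $\varphi\mapsto\varphi^\sigma$ from $\Sol(N)$ to $\Sol(N^\sigma)$ such that $\varphi^\sigma(T\omega)=T\varphi(\omega)$ for all $\omega\in N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first assertion holds because $\cU$ contains fundamental matrices and has no new constants. The kernel of the restriction is $\Sol(N/N')$, so the second assertion follows by counting dimensions.

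(2) By \eqref{eq:sigmaforms}, $N^\sigma$ is the $K$-span of $\sigma N$. Since $K\otimes_{\sigma K}\Omega_{\sigma K/\CC}\to\Omega$ is injective, $\sigma$ carries a basis of $N$ to a basis of $N^\sigma$. So there is a unique $K$-linear map $\varphi^\sigma$ with $\varphi^\sigma(\sigma\omega)=\sigma\varphi(\omega)$ for $\omega\in N$. It is $D$-linear, since
\[
\varphi^\sigma(\nabla\sigma\omega)=\kappa\,\sigma\varphi(\nabla\omega)=\kappa\,\sigma\pa\varphi(\omega)=\pa\,\varphi^\sigma(\sigma\omega).
\]
The map $\varphi\mapsto\varphi^\sigma$ is injective, and the two spaces have the same dimension.
\end{proof}

\begin{definition}
If $\ord(u,v)<\infty$, the \emph{space of variations} of the pair $(u,v)$ is
\[
V(u,v)=\big\{\varphi(\omega(u,v)) : \varphi\in\Sol(D\omega(u,v))\big\}\subset\cU .
\]
\end{definition}

\noindent It is the solution space of the monic operator of least order which annihilates $\omega(u,v)$. By Lemma \ref{lem:sol}(1), in this definition we may let $\varphi$ range over $\Sol(N)$ for any finite dimensional $D$-module $N$ containing $\omega(u,v)$. Lemmas \ref{lem:dim} and \ref{lem:sol}, with \eqref{eq:cocycle} and \eqref{eq:sigmaforms}, give
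\begin{equation}\label{eq:V}
\begin{gathered}
\dim_\CC V(u,v)=\ord(u,v),\qquad TV(u,v)=V(\sigma u,\sigma v),\\
V(u,w)\subset V(u,v)+V(v,w).
\end{gathered}
\end{equation}

\section{Proof of the main theorem \ref{MainThm}}\label{proofMainThm}

Let $x_0\in K$ be non-constant, put $x_n=\sigma^nx_0$, and assume that $\ord(x_0,x_1)$ is finite. We set
\[
\omega_j=\omega(x_j,x_{j+1}),\qquad N_{a,b}=\sum_{a\le j<b}D\omega_j,\qquad V_n=V(x_0,x_n).
\]
We regard $\cU$ as a $\CC[T]$-module. The following statement is more precise than Theorem \ref{MainThm}, and we shall need it again in Section \ref{applications}.

\begin{proposition}\label{prop:U}
There are a finite dimensional $\CC$-subspace $U$ of $\cU$ and integers $p,c_0$ such that, for all $n\ge p$, the space $V_n$ contains
\[
U+TU+\dots+T^{n-p}U
\]
as a subspace of codimension at most $c_0$. Consequently $\ord(x_0,x_n)=n\tau+O(1)$, where $\tau$ is the rank of the $\CC[T]$-module $\CC[T]U$.
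\end{proposition}

\begin{proof}
For $0\le a\le b$ consider the space of finite sequences
\[
W_{a,b}=\big\{(\varphi(\omega_j))_{a\le j<b} : \varphi\in\Sol(N_{a,b})\big\}.
\]
These spaces are finite dimensional. We have $T\omega_j=\omega_{j+1}$ by \eqref{eq:sigmaforms}, so Lemma \ref{lem:sol} gives the following two properties.
\begin{enumerate}
\item[(R)] If $[a',b')\subset[a,b)$, restriction of sequences maps $W_{a,b}$ onto $W_{a',b'}$.
\item[(S)] The shift $t$, defined by $(tw)_{j+1}=Tw_j$, maps $W_{a,b}$ bijectively onto $W_{a+1,b+1}$.
\end{enumerate}
Let $s(w)=\sum_jw_j$. By \eqref{eq:cocycle} we have $\omega(x_0,x_n)=\omega_0+\dots+\omega_{n-1}$, and therefore
\begin{equation}\label{eq:sum}
V_n=s(W_{0,n}).
\end{equation}
By Lemma \ref{lem:last}, proved at the end of this section, there are an integer $p$ and a space $Z$ such that $Z+tZ+\dots+t^{n-p}Z$ is a subspace of $W_{0,n}$ of bounded codimension for $n\geq p$. Since $s(tw)=Ts(w)$, the first assertion holds with $U=s(Z)$.

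For the second, recall the Hilbert function of a finitely generated module over $\CC[T]$: if the module is generated by a finite dimensional space $U$ and has rank $\tau$, then
\begin{equation}\label{eq:hilbert}
\dim(U+TU+\dots+T^nU)=n\tau+O(1).
\end{equation}
We conclude by \eqref{eq:V}.
\end{proof}

Now let $f$ be a differentially algebraic self-map, let $\sigma$ be its substitution and let $x_0=z$. Proposition \ref{prop:U} gives an integer $\tau(f)\ge0$ with $\ord f^n=n\tau(f)+O(1)$. By \eqref{eq:triangle} we have $\ord f^{kn}\le k\ord f^n$. Dividing by $k$ and letting $k$ tend to infinity, we get $n\tau(f)\le\ord f^n$. This proves Theorem \ref{MainThm}, subject to the following lemma. In it, finite sequences are extended by zero.

\begin{lemma}\label{lem:last}
There are an integer $p$, a subspace $Z$ of $W_{0,p}$ and a constant $c_0$ such that, for all $n\ge p$, the sum $Z+tZ+\dots+t^{n-p}Z$ is a subspace of $W_{0,n}$ of codimension at most $c_0$.
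\end{lemma}

\begin{proof}
Put $\ell(n)=\dim W_{0,n}$. By (S) this is also the dimension of $W_{a,a+n}$. For $a\le b\le c\le e$, restriction embeds $W_{a,e}$ in the fibre product of $W_{a,c}$ and $W_{b,e}$ over $W_{b,c}$. By (R) we get
\begin{equation}\label{eq:submod}
\ell(e-a)\le\ell(c-a)+\ell(e-b)-\ell(c-b).
\end{equation}
Taking $(a,b,c,e)=(0,1,n,n+1)$ we see that the non-negative integers $\ell(n+1)-\ell(n)$ do not increase. So there is an $m\geq1$ such that $\ell$ is an affine function of $n$ for $n\ge m$. If $c-b\ge m$, then \eqref{eq:submod} is an equality and the embedding is bijective. In other words, \emph{two admissible sequences which agree on an overlap of length at least $m$ can be glued.}

For $n\ge2m$ let
\[
Z_n=\{w\in W_{0,n} : w_j=0 \text{ for } j<m \text{ and for } j\ge n-m\}.
\]
This subspace has codimension at most $2\ell(m)$ in $W_{0,n}$. Let $w\in Z_n$. Gluing $w$ to the zero element of $W_{n-m,n+1}$, and $tw$ to the zero element of $W_{0,m+1}$, we obtain
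\[
Z_n+tZ_n\subset Z_{n+1}.
\]
Let $Y_n\subset \cU$ be the image of the map $w\mapsto w_{n-m}$ on $Z_{n+1}$. By (R) the kernel of this map is $Z_n$. We have $TY_n\subset Y_{n+1}$ and $\dim Y_n\le\ell(1)$, and $T$ is injective. Hence there is a $p>2m$ such that $Y_n=TY_{n-1}$ for all $n\ge p$.

Let $n\ge p$ and $w\in Z_{n+1}$. We can write $w_{n-m}=Tw'_{n-1-m}$ with $w'\in Z_n$, and then $w-tw'\in Z_n$. Thus $Z_{n+1}=Z_n+tZ_n$. By induction $Z_n=Z_p+tZ_p+\dots+t^{n-p}Z_p$, and we take $Z=Z_p$ and $c_0=2\ell(m)$.
\end{proof}

\section{Applications}\label{applications}

\subsection{Entire functions}

We use two published results. We denote the Nevanlinna characteristic by $\mathrm T(\rho,\cdot)$.

\begin{theorem}[Steinmetz {\cite[Satz 1]{St}}, \emph{see} also {\cite[\S2.3]{AB}}]\label{thm:steinmetz}
Let $G$ be a non-constant entire function. Let $F_0,\dots,F_m$ and $h_0,\dots,h_m$ be non-zero meromorphic functions on $\CC$ such that $\sum F_j(G)h_j=0$. Assume that $\sum\mathrm T(\rho,h_j)=O(\mathrm T(\rho,G))$ as $\rho\to\infty$ outside a set of finite measure. Then $\sum P_j(G)h_j=0$ for some polynomials $P_j$, not all zero.
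\end{theorem}

\begin{theorem}[Bergweiler \cite{Be}]\label{thm:bergweiler}
The iterates of a transcendental entire function do not all satisfy one and the same algebraic differential equation.
\end{theorem}

Let $g$ be a transcendental entire function. Let $K$ be the field of meromorphic functions on $\CC$, let $\sigma$ be the substitution of $g$, and put $x_n=g^n$. Denote by $L_n$ the field generated over $\CC$ by $x_0=z,x_1,\dots,x_n$ and all their derivatives. By the chain rule,
\[
L_{n+1}=L_n\cdot\sigma^nF(z,g),\qquad \sigma^nF(z,g)=F(x_n,x_{n+1}).
\]

\begin{lemma}\label{lem:disjoint}
The fields $L_n$ and $\sigma^nK$ are linearly disjoint over $\CC(x_n)$.
\end{lemma}

\begin{proof}
As $g$ is transcendental, we have $\mathrm T(\rho,x_j)=O(\mathrm T(\rho,x_{j+1}))$ for all $j$ \cite{Cl}. Moreover $\mathrm T(\rho,h')=O(\mathrm T(\rho,h))$ outside a set of finite measure, for every non-constant meromorphic function $h$ \cite[Chapter 3]{Hay}. So every $h\in L_n$ satisfies $\mathrm T(\rho,h)=O(\mathrm T(\rho,x_n))$ outside such a set. By Theorem \ref{thm:steinmetz} with $G=x_n$, elements of $L_n$ which are linearly dependent over $\sigma^nK$ are linearly dependent over $\CC(x_n)$.
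\end{proof}

\begin{proposition}\label{prop:positive}
If $g$ is differentially algebraic, then $\tau(g)\ge1$.
\end{proposition}

\begin{proof}
Put $r=\ord g$. Since $g$ is transcendental, $r\ge1$. Lemma \ref{lem:disjoint} gives $\td L_n=1+nr$. By Lemma \ref{lem:dim} and \eqref{eq:cocycle} we have $K\,dL_n=K\,dz\oplus N_{0,n}$. Hence $\dim N_{0,n}=nr$, and the sum of the modules $D\omega_j$ is direct. The values $\varphi(\omega_j)$ can therefore be chosen independently, and \eqref{eq:sum} becomes
\[
V_n=V_1+TV_1+\dots+T^{n-1}V_1 .
\]

Suppose that $\tau(g)=0$. Then the increasing sequence $(V_n)$ has bounded dimension, so for some $k$ the non-zero space $V_k$ is stable under $T$. Let $v\in V_k$ be an eigenvector of $T$, with eigenvalue $c$. Here $\kappa=g'$, so $\sigma v=c\,g'v$, and by induction $\sigma^nv=c^nx_n'v$. Taking logarithmic derivatives, we see that $u=v'/v$ satisfies
\begin{equation}\label{eq:affine}
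x_n''=x_n'\,\big(x_n'\,\sigma^nu-u\big)\qquad\text{for all } n\geq0 .
\end{equation}

The form $\omega(x_0,x_k)$ lies in $\Omega_{L_k/\CC}$, so its minimal annihilating operator has coefficients in $L_k$. This operator kills $v$, and $\td L_k$ is finite. Hence $u$ is differentially algebraic, and the field $\CC(z,u,u',\dots)$ is finitely generated. Choose generators which include $z$ and $u$, and invert a common denominator of their derivatives. We obtain a finitely generated $\CC$-algebra $B\subset\cU$ which contains $z$ and $u$ and is stable under $\pa$.

Let $y$ be an indeterminate. On the finitely generated domain $\cA=(B\otimes_\CC B)[y]$ define a derivation $\delta$ by
\[
\delta(a\otimes b)=a'\otimes b+y\,(a\otimes b'),\qquad \delta y=y\,\big(y\,(1\otimes u)-u\otimes1\big).
\]
Put $X=z\otimes1$ and $Y=1\otimes z$. Since $\cA$ has finite transcendence degree, there is a non-zero polynomial $P$ with $P(X,Y,\delta Y,\dots,\delta^mY)=0$. For each $n$, consider the homomorphism $\cA\to\cU$ given by $a\otimes b\mapsto a\,\sigma^nb$ and $y\mapsto x_n'$. It commutes with the derivations by \eqref{eq:chain} and \eqref{eq:affine}, and it sends $X$ to $z$ and $Y$ to $g^n$. So every iterate of $g$ satisfies the equation $P=0$. This contradicts Theorem \ref{thm:bergweiler}.
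\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entire}]
(1) If $g$ is differentially algebraic, we apply Theorem \ref{MainThm} and Proposition \ref{prop:positive}. If it is not, the functions $g^{(i)}(x_{n-1})$, $i\ge0$, are algebraically independent over $\CC(x_{n-1})$, hence over $L_{n-1}$ by Lemma \ref{lem:disjoint}. For each $k$, those with $i\le k$ generate the same field over $L_{n-1}$ as $x_n,x_n',\dots,x_n^{(k)}$. So $\ord g^n=\infty$.

(2) We have $\ord g^n=\ord f^{kn}$ for all $n$. Thus $g$ is differentially algebraic and $\tau(g)=k\,\tau(f)$. The bounds for $\tau(g)$ are given by Proposition \ref{prop:positive} and Theorem \ref{MainThm}.
\end{proof}

\subsection{Fractional iterates at a fixed point}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Let $K=\CC((z))=\CC((\zeta))$, where $\zeta\circ g=\lambda\zeta$. Since $\lambda$ is not a root of unity and $f$ commutes with $g$, we have $\zeta\circ f=\mu\zeta$ for some $\mu\ne0$. We use the derivation $\pa=\zeta\,d/d\zeta$, for which both substitutions have $\kappa=1$.

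By the formal theory of linear differential equations \cite[\S3.2]{PS}, every linear system over $K$ has a fundamental matrix with entries in the domain
\[
\cR=\bigoplus_qe^{q}\,\cR_0,\qquad \cR_0=\CC((\zeta))\big[(\zeta^\alpha)_{\alpha\in\CC},\log\zeta\big],
\]
where $q$ runs over $\bigcup_{m\geq1}\zeta^{-1/m}\CC[\zeta^{-1/m}]$. The field of fractions $\cU$ of $\cR$ has field of constants $\CC$. For $l\in\CC$, the rules $\zeta^\alpha\mapsto e^{\alpha l}\zeta^\alpha$ and $\log\zeta\mapsto\log\zeta+l$, applied also to the exponents $q$, define an automorphism of $\cR$. These automorphisms commute with each other and with $\pa$. Let $T_g$ and $T_f$ be those attached to fixed logarithms $l$ of $\lambda$ and $l'$ of $\mu$. They make $\cU$ a solution field for both substitutions, and all spaces of variations lie in $\cR$.

Put $x_n=T_g^nz$, $y_n=T_fx_n$ and $r=\ord f$, so that $\ord(x_n,y_n)=r$ for all $n$. By \eqref{eq:V},
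\[
T_fV_n=V(y_0,y_n)\subset V(y_0,x_0)+V_n+V(x_n,y_n),
\]
and so $\dim(V_n+T_fV_n)\le n\tau+O(1)$, where $\tau=\tau(g)$. Let $U$ be as in Proposition \ref{prop:U}, and let $M=\CC[T_g]U$, a module of rank $\tau$. By \eqref{eq:hilbert}, applied to $U+T_fU$, the module $M+T_fM$ has rank at most $\tau$. Hence $T_f$ preserves the $\tau$-dimensional subspace $M\otimes\CC(T_g)$ of $\cR\otimes_{\CC[T_g]}\CC(T_g)$. As $\tau>0$, we can choose $v\in M$ which is not a torsion element over $\CC[T_g]$. The vectors $v,T_fv,\dots,T_f^\tau v$ are linearly dependent over $\CC(T_g)$. Therefore
\begin{equation}\label{eq:Q}
Q(T_g,T_f)\,v=0
\end{equation}
for some non-zero polynomial $Q$ in two variables.

Suppose that $\lambda$ and $\mu$ are multiplicatively independent, and write $v=\sum e^qv_q$. The group $\ZZ^2$ acts freely, through $T_g$ and $T_f$, on the non-zero exponents $q$. If $v_q\neq0$ for some $q\ne0$, identify the orbit of $q$ with $\ZZ^2$ and order it lexicographically. Apply the largest monomial of $Q$ to the largest non-zero component of $v$ in this orbit. The result is a non-zero component of $Q(T_g,T_f)v$ which no other term can cancel, contrary to \eqref{eq:Q}.

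So $v\in\cR_0$, and we can write $v=\sum_\alpha\zeta^\alpha p_\alpha(\log\zeta)$. Here the polynomials $p_\alpha$ have degree at most some $d$, and $\alpha$ runs over a finite union of sets $\alpha_0+\ZZ_{\ge0}$. The operators $T_g$ and $T_f$ act term by term. On the finite dimensional space $\zeta^\alpha\CC[\log\zeta]_{\le d}$ they have the single eigenvalues $e^{\alpha l}$ and $e^{\alpha l'}$. Since $v$ is not a torsion element, infinitely many $p_\alpha$ are non-zero. By \eqref{eq:Q}, there is an $\alpha_0$ such that
\[
Q\big(e^{\alpha_0l}\lambda^j,\;e^{\alpha_0l'}\mu^j\big)=0\qquad\text{for infinitely many } j\ge0 .
\]
The left hand side is a non-zero linear recurrence in $j$. Its roots are monomials in $\lambda$ and $\mu$, and no quotient of two distinct roots is a root of unity. This contradicts the theorem of Skolem, Mahler and Lech \cite{Le}.

Thus $\mu^k=\lambda^m$ for some $(k,m)\ne(0,0)$. As $\lambda$ is not a root of unity, we may take $k\ge1$, and then $f^k=g^m$. The symmetry of $\ord(u,v)$ shows that $\tau(g^{-1})=\tau(g)$. Hence $k\,\tau(f)=|m|\,\tau(g)$. Finally, if $f=g^t$ with $t$ real and $|\lambda|\ne1$, comparing absolute values gives $t=m/k$.
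\end{proof}

\subsection{Towers of exponentials}

In this subsection $K=\CC((z-z_0))$ and $\pa=d/dz$. We need the following theorem of Ax \cite{Ax}: if $u_1,\dots,u_m\in\CC[[z-z_0]]$ are $\QQ$-linearly independent modulo $\CC$, and $m\geq1$, then
\begin{equation}\label{eq:Ax}
\td\CC(u_1,\dots,u_m,e^{u_1},\dots,e^{u_m})\ge m+1 .
\end{equation}

Let $g=R(e^{az})$ and $h=S(e^{bz})$ be as in Theorem \ref{thm:conj}. A \emph{$g$-tower} is a sequence $(x_n)_{n\geq0}$ of non-constant elements of $\CC[[z-z_0]]$ with $x_{n+1}=g(x_n)$. We put $s_n=e^{ax_n}$. Then $x_{n+1}=R(s_n)$, and $s_n$ is algebraic over $\CC(x_{n+1})$.

\begin{lemma}\label{lem:tower}
The terms of a $g$-tower are algebraically independent over $\CC$. We have $\ord(x_0,x_n)=n$, and the fields $F(x_0,x_n)$ and $\CC(x_0,\dots,x_n)$ have the same algebraic closure.
\end{lemma}

\begin{proof}
If $x_0,\dots,x_n$ are algebraically independent, then \eqref{eq:Ax}, applied to $ax_0,\dots,ax_n$, shows that $x_0,\dots,x_{n+1}$ are too. So the first assertion follows by induction, and $x_0,s_0,s_1,\dots$ are algebraically independent as well. We have
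\begin{equation}\label{eq:deriv}
\pa x_j=\pa x_0\prod_{i<j}a\,s_iR'(s_i),
\end{equation}
and the rational function $sR'(s)$ is not constant. Hence the elements $1/\pa x_j$ are linearly independent over $\CC$.

Put $\eta_j=ds_j/(as_j)-dx_j$. These forms are linearly independent over $K$, and they satisfy $\nabla\eta_j=0$ and $\omega(x_j,x_{j+1})=\eta_j/\pa x_j$. Thus
\[
\nabla^k\omega(x_0,x_n)=\sum_{j<n}\pa^k(1/\pa x_j)\,\eta_j .
\]
The Wronskian of the $1/\pa x_j$, $j<n$, is non-zero, so $\ord(x_0,x_n)=n$ by Lemma \ref{lem:dim}. By \eqref{eq:deriv}, $F(x_0,x_n)$ is contained in $\CC(x_0,s_0,\dots,s_{n-1})$, which has the same transcendence degree $n+1$. This gives the last assertion.
\end{proof}

\begin{proposition}\label{prop:merge}
Let $(x_n)$ be a $g$-tower and $(y_n)$ an $h$-tower. Assume that there are integers $p,q\geq1$ and $r$ such that $\ord(x_{pn},y_{qn})\le r$ for all $n\ge0$. Then $p=q$, and $y_j=\alpha x_i+\beta$ for some $i,j\ge0$ and $\alpha,\beta\in\CC$. If $g=\lambda e^z$ and $h=\mu e^z$, then $\lambda=\mu$ and $y_j=x_i$ for some $i,j$.
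\end{proposition}

\begin{proof}
Lemma \ref{lem:tower} and \eqref{eq:triangle} give $|pn-qn|\le2r$ for all $n$, so $p=q$.

Let $n$ be a multiple of $p$. The compositum $E$ of $F(x_0,x_n)$, $F(x_0,y_0)$ and $F(x_n,y_n)$ has transcendence degree at most $n+1+2r$. It is stable under $\pa_{x_0}$, so it contains $F(y_0,y_n)$. By Lemma \ref{lem:tower}, the $x_j$ and $y_j$ with $j\le n$ are all algebraic over $E$. With $X=\CC(x_0,x_1,\dots)$ we deduce the upper bound
\begin{equation}\label{eq:upper}
\td_XX(y_0,y_1,\dots)\le2r .
\end{equation}

Let $\Lambda=\CC+\sum_i\QQ\,ax_i$ and $\Lambda'=\Lambda+\sum_j\QQ\,by_j$. Suppose that $u_1,\dots,u_m$ are chosen among the $by_j$ and are $\QQ$-linearly independent modulo $\Lambda$. Apply \eqref{eq:Ax} to $ax_0,\dots,ax_n,u_1,\dots,u_m$ and subtract $\td\CC(x_0,\dots,x_{n+1})=n+2$. Letting $n$ tend to infinity, we obtain the lower bound
\begin{equation}\label{eq:lower}
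\td_XX(y_0,y_1,\dots)\ge m .
\end{equation}
By \eqref{eq:upper}, the space $\Lambda'/\Lambda$ has finite dimension, so we may take for $u_1,\dots,u_m$ a basis of it. Then all the $y_j$ lie in $X(u_1,\dots,u_m)$, and \eqref{eq:lower} shows that the $u_k$ are algebraically independent over $X$. Thus \emph{the $x_i$ and the $u_k$ are independent variables, and each $y_j$ is a polynomial of degree one in them.}

Put $t_j=e^{by_j}$. Since $\Lambda'/\Lambda$ has finite dimension, there is a linear relation $\sum_{j\le N}n_jby_j+\sum_im_iax_i\in\CC$ with integer coefficients and $n_N\ne0$. Taking exponentials,
\begin{equation}\label{eq:mult}
\prod_{j\le N}t_j^{n_j}\prod_is_i^{m_i}\in\CC^\times .
\end{equation}
We claim that $y=y_{N+1}$ is an affine function of one of the $x_i$. Suppose that it is not. Let $w$ run over the finite list made of the $y_{j+1}$ with $j<N$ and the $x_{i+1}$ with $m_i\neq0$. The linear part of $w$ is not proportional to that of $y$; for $w=y_{j+1}$ this follows from Lemma \ref{lem:tower}. So there is a derivation $\delta_w$, with constant coefficients in the variables $x_i,u_k$, such that $\delta_ww=0$ and $\delta_wy=1$. Let $\delta$ be any derivation with constant coefficients such that $\delta y=1$. All these derivations extend to the algebraic closure of $X(u_1,\dots,u_m)$, they commute, and they act on $\CC(t_N)$ as $d/dy$.

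Taking the logarithmic derivative of \eqref{eq:mult} with respect to $\delta$, we get
\[
n_N\,\phi+\sum_w\phi_w=0,\qquad \phi=\frac1{t_N}\frac{dt_N}{dy},
\]
where $\phi_w$ is algebraic over $\CC(w)$. The product of the $\delta_w$ kills every $\phi_w$. Hence some power of $d/dy$ kills $\phi$, and $\phi$ is a polynomial in $y=S(t_N)$. But then $dt_N/t_N$ is the differential of a rational function of $t_N$, which is impossible because it has a non-zero residue. This proves the claim.

Now let $g=\lambda e^z$ and $h=\mu e^z$. We show that in any relation $y_j=\alpha x_i+\beta$ we have $\alpha=1$. As $y_j\in\Lambda'$ and the variables are independent, $\alpha$ is a non-zero rational number $k/k'$, with $k'>0$. So $y_{j+1}^{k'}$ is a constant multiple of $x_{i+1}^k$. Since $y_{j+1}$ is a polynomial of degree one, this forces $k=k'$. It follows that $y_{j+1}$ is a constant multiple of $x_{i+1}$, and by what we have just shown $y_{j+1}=x_{i+1}$. Then $y_{j+2}=(\mu/\lambda)x_{i+2}$, and for the same reason $\mu=\lambda$.
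\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conj}]
Put $x_n=g^n$ and $y_n=h^n\circ f$. Then $y_{qn}=f\circ x_{pn}$, so $\ord(x_{pn},y_{qn})=\ord f$ for all $n$. We apply Proposition \ref{prop:merge}.
\end{proof}

\begin{remark}
Lemma \ref{lem:tower} shows that $\ord g^n=n$ also when $g=R(e^{az})$ has poles. By Theorem \ref{MainThm}, a self-map $f$ with $f^k=g$ and $k\ge2$ is then hypertranscendental. This covers $g=\tan z$.
\end{remark}

\subsection{Half-exponential functions}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
Suppose that $f$ satisfies an algebraic differential equation of order at most $r$. We may assume that its coefficients are real. Let $O$ be the open set of points near which $f$ is analytic; at these points the germ of $f$ has differential order at most $r$.

The set $O$ is dense. Indeed, let $I$ be an open interval. Among the non-zero real polynomials $P(x,Y_0,\dots,Y_s)$, $s\le r$, such that $P(x,f,\dots,f^{(s)})=0$ on some open subinterval of $I$, choose one with $s$ minimal, and then of minimal degree in $Y_s$. This degree is positive, and $\pa P/\pa Y_s$ is non-zero at some point of the subinterval along $f$. Near that point the implicit function theorem expresses $f^{(s)}$ as an analytic function of $x,f,\dots,f^{(s-1)}$. So $f$ is analytic there.

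Since $f(x)>x$, the function $f$ is not constant, and $f'$ does not vanish on some interval. By Baire's theorem this interval contains a point $z_0$ such that $\exp^n(z_0)\in O$ for all $n\ge0$. Consider the Taylor series at $z_0$ of
\[
x_n=\exp^n\qquad\text{and}\qquad y_n=\exp^n\circ f=f\circ\exp^n .
\]
They form two $\exp$-towers, and $\ord(x_n,y_n)$ is the differential order of the germ of $f$ at $\exp^n(z_0)$, which is at most $r$. Proposition \ref{prop:merge} gives $\exp^j(f(z_0))=\exp^i(z_0)$ for some $i,j$. But the sequence $\exp^i(z_0)$ is increasing, and $\exp^j(f(z_0))$ lies strictly between its consecutive terms $\exp^j(z_0)$ and $\exp^{j+1}(z_0)$. This is a contradiction.

Finally, let $f$ be continuous with $f^k=\exp$ and $k\ge2$. Then $f$ commutes with $\exp$, it is injective, and it has no fixed point. Hence $f(x)-x$ has constant sign, which must be positive because $f^k(x)>x$. So $x<f(x)<f^k(x)=e^x$, and the first part applies.
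\end{proof}

\end{document}
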